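# A Local Classification of Complexes of Curves

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Let Σ be a compact orientable surface whose components have negative Euler number. Harvey's complex of curves C(Σ) has a vertex for each isotopy class of essential non-peripheral simple loops, and a simplex for each disjoint family of such classes [Hav]. We allow Σ to be disconnected, in which case C(Σ) is a join. With this convention, every link in a curve complex is again a curve complex.

The complex was conceived as a counterpart of a Tits building. Tits determined the automorphisms of the buildings of algebraic groups. He also classified the thick irreducible spherical buildings of rank at least three [Ti], and showed how to recognize buildings from their residues of rank at most three [Ti1].

The counterpart of the first result is the theorem of Ivanov, Korkmaz and Luo that, with a few exceptions, automorphisms of C(Σ) come from homeomorphisms ([Iv], [Ko], [Lu]). It has been extended to finite subcomplexes [AL], to quasi-isometries [RS], and to a large class of complexes of subsurfaces [BrM]. In all this work the surface is given in advance.

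This paper proves a counterpart of the other two results. We start from an abstract complex, with no surface and no group, and ask whether its small links force it to come from a surface. This is a combinatorial form of Grothendieck's principle that the theory of surfaces can be reconstructed from its lowest levels ([Gr], [Lu1]). The answer is yes, apart from exactly two infinite series of exceptions.

A simplicial complex has *rank n* if it is pure of dimension n−1. Its maximal simplices are *chambers*. A *gallery* is a sequence of chambers in which consecutive ones share n−1 vertices. A *residue of rank r* is the link of a simplex with n−r vertices.

We call X a *curve geometry* if it has rank at least 3, any two chambers are joined by a gallery, and every residue of rank 3 is isomorphic to a curve complex. Let $\tilde X$ denote its universal cover in the sense of Tits (see 2.2). Irreducibility is defined in 2.1.

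In §5 we construct complexes $E_n$ and $E'_n$ from the Hermitian forms

$$-|z_0|^2+|z_1|^2+\dots+|z_n|^2,\qquad -|z_0|^2+|z_1|^2+\dots+|z_{n-1}|^2+2|z_n|^2$$

over the Eisenstein integers.

**Theorem.** *(a) The universal cover of any curve geometry is a join of curve complexes and complexes $\tilde E_m$, $\tilde E'_m$ with m ≥ 4. In particular, the universal cover of an irreducible curve geometry of rank n is $\tilde E_n$, $\tilde E'_n$, or the curve complex of a connected surface.*

*(b) For each n ≥ 4, both $E_n$ and $E'_n$ are irreducible curve geometries of rank n. Their universal covers are isomorphic neither to each other nor to any curve complex.*

*(c) Residues of rank 2 do not suffice: there is a simply connected 2-complex which is not a curve complex, although all its vertex links are.*

**Corollary.** *A simply connected simplicial complex of dimension at least 3 whose vertex links are curve complexes is itself a curve complex, with exactly two exceptions. These are the 3-dimensional complexes $\tilde E_4$ and $\tilde E'_4$.*

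The complex $E_4$ is obtained from the moduli space of smooth cubic surfaces in the way that C(Σ) is obtained from the moduli space of curves. The boundary of that moduli space was recently studied in [ABL].

The proof starts from Luo's idea of studying C(Σ) through its modular (Farey) structures and its pentagons. In an abstract geometry, a residue of rank 1 inherits a Farey structure from each neighboring vertex, and these structures may differ by an isogeny of degree 2. Pentagons show that three neighbors can be arranged in only four ways. Two of these occur on surfaces, and the other two lead to $E_n$ and $E'_n$.

The same analysis lets us continue a local isomorphism along galleries, following the scheme used for buildings in [Ti] and [MR]. The existence of the exceptional series rests on the uniformization theorems of Deligne–Mostow and Allcock–Carlson–Toledo.

In §2 we describe the residues of rank at most 3. In §3 we classify triples of neighbors. The extension theorem is proved in §4, and the exceptional complexes are built in §5. The main theorem is proved in §6.

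## §2. Preliminaries

### 2.1. Notation

We write $\Sigma_{g,b}$ for the connected surface of genus g with b holes. A *boundary class* is a curve which bounds a pair of pants together with two holes. We use the following results of [Lu] (see also [Ko]).

- The hyperelliptic involutions give $C(\Sigma_{1,2})\cong C(\Sigma_{0,5})$ and $C(\Sigma_{2,0})\cong C(\Sigma_{0,6})$.
- The complexes $C(\Sigma_{0,6})$ and $C(\Sigma_{1,3})$ are not isomorphic.
- All automorphisms of $C(\Sigma_{0,5})$, $C(\Sigma_{0,6})$ and $C(\Sigma_{1,3})$ come from homeomorphisms.

Let c be a chamber of a curve geometry. For J ⊂ c, let $R_J=R_J(c)$ be the link of c−J. The set $P_v=R_{\{v\}}$ is the *panel* of v. To *move* v is to replace it in c by another element of $P_v$.

A residue $R_{\{v,k\}}$ is either a complete bipartite graph or a copy of $C(\Sigma_{0,5})$. In the second case we write v ∼ k, say that v and k are *adjacent*, and call k a *neighbor* of the panel $P_v$. The neighbors of $P_v$ do not change when v moves.

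The graph on c defined by ∼ is the *diagram* of c. On a surface, two curves of a pants decomposition are adjacent when they lie on a common pair of pants, so the diagram is the adjacency graph of [BeM]. Looking at this description in the residue $R_{\{v,k,l\}}$ gives:

(2.1) *If k or l is not a neighbor of $P_v$, then moving v does not affect whether k ∼ l.*

Hence moves preserve the components of the diagram. The geometry is *irreducible* if its diagrams are connected.

### 2.2. The universal cover

Two galleries are *homotopic* if they differ by insertions and deletions of closed galleries, each lying in a residue of rank 2. Fix a base chamber. For each homotopy class of galleries starting there, take a copy of the last chamber. Glue two copies along their common face when one class is obtained from the other by adding a step. The resulting union of simplices is $\tilde X$.

Residues of rank 2 lift isomorphically, so $\tilde X$ has the same diagrams as X. The universal cover of a join is the join of the universal covers, since moves in different factors commute up to homotopy.

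**Lemma 2.1.** *Suppose that all residues of rank 2 are connected, and that all residues of rank at least 3, including X, are simply connected. Then $\tilde X=X$. In particular this holds for curve complexes.*

*Proof.* In rank 2 this is the definition. In higher rank, induction shows that a closed gallery whose chambers share a vertex is null-homotopic. Thus $\tilde X\to X$ is a covering map, and so an isomorphism. Curve complexes satisfy the hypothesis by Harer's computation of their homotopy type [Har]. □

Consequently the residues of rank 3 of a curve geometry also lift isomorphically.

### 2.3. Farey structures

A lattice in $\mathbf Q^2$ defines a graph on $\mathbf QP^1$, in which two lines are joined if they are spanned by the members of a basis of the lattice. A *Farey structure* Λ on a set P is a graph structure isomorphic to this one. Its automorphism group is PGL(2,**Z**).

Reduction modulo 2 divides P into three *colours*. A colour x determines a sublattice of index 2, and hence a second Farey structure $\Lambda^x$ on P. We call Λ and $\Lambda^x$ *isogenous*. The tree of PGL(2,**Q**₂) gives:

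(2.2) *The set P−x is a colour of $\Lambda^x$, and $(\Lambda^x)^{P-x}=\Lambda$. If x ≠ y, then $\Lambda^x$ and $\Lambda^y$ are neither equal nor isogenous.*

An *orientation* of P is one of the two cyclic orders coming from $\mathbf RP^1$. Isogenous structures have the same two orientations.

The automorphisms of Λ fixing a point v = ∞ are the maps t ↦ ±t+m. Such a map exchanges the two colours not containing v if m is odd, and preserves all colours if m is even.

The curves in $\Sigma_{0,4}$ or $\Sigma_{1,1}$ carry a *standard* Farey structure, given by slopes. Let k be a neighbor of a panel $P=P_v$. Then P is the link of k in $R_{\{v,k\}}\cong C(\Sigma_{0,5})$, that is, the set of curves in a four-holed sphere. We denote the resulting structure on P by $\Lambda_k$. An orientation of $\Sigma_{0,5}$ orients both $P_v$ and $P_k$, and we call such orientations *matched*. These notions are intrinsic by 2.1.

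We need to know how they look when the residue is presented as $C(\Sigma_{1,2})$. If k is separating, then $\Lambda_k$ is the standard structure of the one-holed torus.

If k is non-separating, write its complement as the pillowcase $\mathbf R^2/(2\mathbf Z^2,\pm1)$, punctured at the image of $\mathbf Z^2$, and let Λ be its standard structure. The hyperelliptic involution acts as translation by a vector $t\in\mathbf Z^2-2\mathbf Z^2$. The quotient is the pillowcase of the lattice $2\mathbf Z^2+\mathbf Zt$. The slopes congruent to t modulo 2 separate the two copies of k from the two holes. Therefore:

(2.3) *If k is non-separating in $\Sigma_{1,2}$, then $\Lambda_k=\Lambda^x$, where x is the colour consisting of the separating curves.*

In both cases an orientation of $\Sigma_{1,2}$ induces matched orientations.

### 2.4. Residues of rank three

Let k and l be neighbors of $P=P_v$, and let $U_{kl}$ be the set of those v ∈ P for which k ∼ l. The residue $R_{\{v,k,l\}}$ is $C(\Sigma_{0,6})$ or $C(\Sigma_{1,3})$, and P consists of the curves in a four-holed sphere having k and l on its boundary. Up to exchanging k and l, there are three possibilities. We call them the *types* of the pair on P.

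- **Type $A_x$.** The curves k, l are boundary classes in $\Sigma_{0,6}$. Then $\Lambda_k=\Lambda_l$. The curves which bound a pair of pants together with k and l form a colour x, and $U_{kl}=x$.
- **Type $B_x$.** The curves k, l are non-separating in $\Sigma_{1,3}$. Then $\Lambda_k=\Lambda_l$, the colour x is defined in the same way, and $U_{kl}=P$.
- **Type k ≻ l.** In $\Sigma_{1,3}$, the curve k is non-separating and l is a boundary class. By (2.3), $\Lambda_k=\Lambda_l^x$ for a colour x, and $U_{kl}=P-x$.

In the first two cases, x is the *mark* of the pair. By (2.2), when $\Lambda_k\ne\Lambda_l$ the direction of ≻ is determined by whether k ∼ l at any one point of P.

The surfaces $\Sigma_{0,6}$ and $\Sigma_{1,3}$ have five kinds of pants decomposition between them. So a connected triple in a diagram is one of the following.

| Name | Curves | Diagram | Types |
|---|---|---|---|
| tripod | three boundary classes in $\Sigma_{0,6}$ | triangle | $A_x$ with v ∈ x on each $P_v$ |
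| chain | two boundary classes in $\Sigma_{0,6}$ and a curve s between them | path | $A_x$ with s ∉ x on $P_s$ |
| necklace | three non-separating curves in $\Sigma_{1,3}$ | triangle | $B_x$ with v ∉ x on each $P_v$ |
| kite | non-separating b, u and a boundary class a (the *apex*) in $\Sigma_{1,3}$ | triangle | $B_x$ with a ∈ x on $P_a$; u ≻ a on $P_b$; b ≻ a on $P_u$ |
| handle | a non-separating u (the *tip*), a curve s bounding a torus containing u, and a boundary class a in $\Sigma_{1,3}$ | path u, s, a | u ≻ a on $P_s$ |

By the table, the diagram, the Farey structures and the marks determine the kind of every connected triple, together with its apex or tip. The three panels of a triangle admit pairwise matched orientations, induced by an orientation of the surface.

**Lemma 2.2.** *If v ≁ j, then moving v changes neither the set $P_j$, nor its neighbors, nor its Farey structures.*

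*Proof.* The set is unchanged because $R_{\{v,j\}}$ is complete bipartite. The neighbors are unchanged by (2.1).

Let k be a neighbor of $P_j$. Either $P_v$ is a join factor of $R_{\{v,j,k\}}$, or the triple is a chain or a handle in which k separates the curves of $P_v$ from those of $P_j$. In either case, any move of v is realized by an automorphism of this residue fixing k and every point of $P_j$. So $\Lambda_k$ is unchanged. □

## §3. Three Neighbors of a Panel

### 3.1. Positions

Let $R\cong C(\Sigma_{0,5})$ be the link of a simplex σ. Number the holes 1, …, 5, and *label* each vertex w of R by the pair of holes which it cuts off. The vertices of R disjoint from w form a panel P(w). The three colours of $\Lambda_w$ on P(w) are the three labels disjoint from w. For i ∉ w, let [i] be the colour whose label is complementary to w ∪ {i}.

For k ∈ σ, the graph R is the link of k in the link of σ−k, which is a residue of rank 3. Inspecting these residues and using (2.3), we see that k has one of the following *positions* in R.

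- **Position ∅.** The residue is a join, and k is a neighbor of no P(w).
- **Position (i).** Here k is a boundary class in $\Sigma_{0,6}$, forming hole i. It is a neighbor of P(w) exactly when i ∉ w. The pair {w,k} then has type $A_{[i]}$.
- **Position (ih).** Here k is non-separating in $\Sigma_{1,3}$, forming holes i and h. It is a neighbor of P(w) unless w has label ih. If w contains h but not i, the type is $B_{[i]}$. If w contains neither, then k ≻ w and $\Lambda_k=\Lambda_w^{ih}$.
- **Position $(i)^*$.** Here k is a boundary class in $\Sigma_{1,3}$, and i is the image of $\partial\Sigma_{1,2}$ in the hyperelliptic quotient. It is a neighbor of P(w) exactly when i ∉ w. Then w ≻ k and $\Lambda_k=\Lambda_w^{[i]}$.

### 3.2. The four arrangements

**Proposition 3.1.** *(a) Any three neighbors of a panel can be named j, k, l so that one of the following holds.*

1. *Their Farey structures are equal, the three marks are distinct, and the number of pairs of type B is 0, 1 or 3.*
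2. *$\Lambda_j=\Lambda_k$, $\Lambda_l=\Lambda_j^x$, l ≻ j, l ≻ k, and {j,k} has mark x.*
3. *Their Farey structures are equal, and the three pairs all have type $A_x$ or all have type $B_x$, for a single colour x.*
4. *$\Lambda_j=\Lambda_k$, $\Lambda_l=\Lambda_j^x$, j ≻ l, k ≻ l, and {j,k} has type $A_x$.*

*(b) For any numbering of the holes of R, the positions (12) and (13) do not occur together, and neither do (1) and (12). The position $(1)^*$ occurs only together with ∅, (1) and $(1)^*$.*

We call a triple *ordinary* in cases 1 and 2, and *exceptional* in cases 3 and 4.

*Proof.* Given neighbors j, k, l of $P=P_v$, we *view the triple from j* by taking $R=R_{\{v,j\}}$ and giving j the label 45. Thus P = P(j), with colours [1] = 23, [2] = 13 and [3] = 12. We often denote a vertex of R by its label.

For an edge e of R, put f(e) = 1 if k ∼ l in the corresponding chamber, and f(e) = 0 otherwise. By (2.1), f is constant on the edges at w unless both k and l are neighbors of P(w).

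*Step 1.* The pairs of positions {(12),(13)}, $\{(1)^*,(2)^*\}$ and $\{(1)^*,(12)\}$ do not occur. Each would give two Farey structures on P(45) which, by (2.2), are neither equal nor isogenous.

*Step 2.* Suppose the three structures on P are equal, and let x, y, z be the colours. We claim:

(i) If {j,k} and {j,l} have types $A_x$ and $A_y$, then {k,l} has type $A_z$ or type B.

(ii) If they have types $A_x$ and $B_y$, then {k,l} has type $A_y$ or $A_z$.

(iii) If they have types $A_x$ and $B_x$, then {k,l} has type B.

Each cyclic ordering of the five holes gives a pentagon in R. We may choose it to pass through any given vertex with one of its labels. We follow f around such a pentagon through j. Take x = 23, y = 13 and z = 12, so that k has position (1).

In (i), l has position (2). On the pentagon 45, 13, 24, 15, 23, the value of f does not change at any of the last four vertices. Hence $U_{kl}$ contains both or neither of x and y.

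In (ii), we may assume that l has position (24). On the pentagon 45, 12, 35, 24, 13, the value does not change at 12, 24 or 13. It does change at 35, since on P(35) the structures of k and l differ, and $U_{kl}$ is the colour 24 or its complement. Hence on P the set $U_{kl}$ contains exactly one of y and z.

In (iii), we may assume that l has position (14). On the pentagon 45, 23, 14, 35, 12, the value changes at 23 and 35, for the reason just given, and does not change at 14 or 12. So f agrees on x and z. Exchanging holes 2 and 3 shows that it agrees on x and y. Since $U_{kl}$ is non-empty, it equals P.

*Step 3.* Suppose that {j,k} and {j,l} have type $B_x$, and that {k,l} has type $A_x$ or type B. We claim that it has type $B_x$.

Take v ∈ x. Then v, j, k, l are pairwise adjacent, and {v,j,k} and {v,j,l} are kites with apex v. If the claim fails, {v,k,l} is a tripod or a necklace.

On $P_k$ we then have $\Lambda_v=\Lambda_l$ and j ≻ v. Since j is adjacent to both v and l, it follows that j ≻ l on $P_k$. So {j,k,l} is a kite with apex l. The same argument on $P_l$ shows that its apex is k, a contradiction.

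*Step 4.* We finish the case of equal structures by counting the pairs of type B.

- If there are none, (i) shows that the marks are all equal or all distinct.
- If there is one, its mark differs from both other marks by (iii). Those two then differ from each other by (ii).
- If there are two, all three marks are equal by (ii). This contradicts Step 3.
- If there are three, Step 3 shows that the marks are all equal or all distinct.

Thus case 1 or case 3 holds. In particular, the types $A_x$ and $B_x$ never occur in the same triple. This excludes the positions {(1),(12)}, which would produce these types on P(23).

*Step 5.* If the structures are not all equal, then by (2.2) we may assume that $\Lambda_j=\Lambda_k$ and $\Lambda_l=\Lambda_j^x$.

Suppose first that l ≻ j. View the triple from j, with x = 23, so that l has position (23). By Steps 1 and 4, k has position (1), (14) or (15). Thus {j,k} has mark x.

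We show that f = 1 on all edges at any vertex labelled 13. If k has position (14) or (15), then on P(13) both k and l have type B with that vertex. So {k,l} has type B there, by Step 4. If k has position (1), Step 4 shows that {k,l} has mark 13 on every panel P(24). So f = 1 on the edges joining 13 to 24, and f is constant on the edges at a vertex 13.

Therefore, on P, the set $U_{kl}$ contains the colour 13 and must equal P−x. This means that l ≻ k, and case 2 holds.

By symmetry, *two neighbors with the same structure always have the same direction of ≻ relative to a third neighbor with a different structure.*

*Step 6.* Let l have position $(1)^*$.

If k had position (23), then on P(j) we would have $\Lambda_k=\Lambda_l$ and k ≻ j ≻ l. This contradicts Step 5.

If k had position (2), Step 5 would give k ≻ l on P(45) and on P(35). The sets $U_{kl}$ on these panels would be the colours 23 and 24 respectively. A path 45, 23, 14, 35 would then begin with f = 1 and end with f = 0. But f changes neither at 23 nor at 14. This completes the proof of (b).

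The remaining case of (a) is j ≻ l and k ≻ l. Viewed from j with x = 23, the vertex l has position $(1)^*$. Since $\Lambda_k=\Lambda_j$, part (b) forces k to have position (1). This is case 4. □

### 3.3. Consequences

**Lemma 3.2.** *The tip of a handle has only one neighbor in the whole diagram.*

*Proof.* Let u, s, a be the handle. In $R_{\{u,s\}}$ the vertex a has position $(1)^*$, where 1 belongs to the label of s. By proposition 3.1(b), no vertex other than s is a neighbor of $P(s)=P_u$. □

**Lemma 3.3.** *Suppose that v ≁ j, and that the other five pairs among v, j, k, l are adjacent. Then the triangles {v,k,l} and {j,k,l} are either a tripod and a necklace, in some order, or two kites with apexes v and j.*

*Proof.* Apply proposition 3.1 to the neighbors v, j, l of $P_k$. Exactly two of their pairs are adjacent. In an exceptional triple the three sets U coincide, so this triple is ordinary.

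In case 1, the pair {v,j} has type A. The other two pairs cannot both have type B, and their marks cannot both contain k. So one has type A with a mark containing k, and the other has type B with a mark not containing k. These give a tripod and a necklace.

In case 2, the two pairs related by ≻ have the same set U, so they are the two adjacent pairs. Thus l ≻ v and l ≻ j, which gives the two kites. □

**Lemma 3.4.** *If v ≁ j, then moving v does not change the marks on $P_j$.*

*Proof.* Let k, l be neighbors of $P_j$ with $\Lambda_k=\Lambda_l$.

Suppose first that v ≁ k; the case v ≁ l is symmetric. If $U_{kl}\ne P_j$, the mark is $U_{kl}$. Otherwise it is the set of j′ ∈ $P_j$ for which {j′,k,l} is a kite, that is, for which $\Lambda_{j'}\ne\Lambda_l$ on the panel of k. By (2.1) and lemma 2.2, moving v affects neither description.

Now suppose that v is adjacent to both k and l. Let v′ and j′ range over $P_v$ and $P_j$. At any chamber containing v′ and j′ in which k ∼ l, lemma 3.3 says that j′ lies in the mark on its own panel if and only if {k,l} has type B on the panel of v′.

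If j′ lies in the mark for one choice of v′, then k ∼ l there, so this type is B. Hence k ∼ l for every choice of v′, and j′ lies in the mark for every choice. □

## §4. An Extension Property of Curve Geometries

Let c and d be chambers of curve geometries X and Y. A *germ* from c to d consists of an isomorphism φ of their diagrams, together with bijections $P_v\to P_{\phi(v)}$ sending v to φ(v). These bijections are required to preserve the structures $\Lambda_k$, the marks, and the matching of orientations.

**Proposition 4.1.** *If there is a germ from a chamber of X to a chamber of Y, then $\tilde X\cong\tilde Y$.*

We first treat the small residues.

**Lemma 4.2.** *For J ⊂ c with |J| ≤ 3, a germ extends uniquely to an isomorphism $\phi_J:R_J(c)\to R_{\phi(J)}(d)$.*

*Proof.* By taking joins we may assume that J is connected. The case |J| = 1 is trivial.

In $\Sigma_{0,5}$, the stabilizer of two disjoint curves is generated by the half twists about them and a reflection. Each half twist translates the panel of its own curve by 1 and fixes the other panel. The reflection reverses both panels. This gives existence and uniqueness for |J| = 2.

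Uniqueness for |J| = 3 follows. Two isomorphisms which agree on the panels of a chamber agree on its residues of rank 2. They therefore agree on the panels of the next chamber in any gallery.

For existence, recall from 2.4 that a germ preserves the kind of a triple and its apex or tip. So φ|J is induced by a homeomorphism. Every pants decomposition is preserved, curve by curve, by an orientation reversing homeomorphism. We may therefore assume that the germ goes from a pants decomposition to itself, fixes each curve, and preserves orientations.

The standard structure of each panel $P_v$ is one of the $\Lambda_k$. So the germ acts on $P_v$ as a translation by an integer $m_v$. It suffices to realize this translation by a homeomorphism acting trivially on the other two panels.

- If v is a boundary class, or the middle curve of a handle, use a power of the half twist of the pair of pants or the one-holed torus which v bounds.
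- If v is a tip, use a power of the Dehn twist about v.
- Otherwise v is the middle of a chain, a vertex of a necklace, or a vertex of a kite other than its apex. The germ then preserves a colour not containing v, so $m_v$ is even. Use a power of the Dehn twist about v, which translates $P_v$ by 2. □

*Proof of proposition 4.1.* Let φ be a germ at c, and let c′ be obtained by moving v to v′. Let d′ be obtained from d by moving φ(v) to the image of v′. Define φ′ on $P_{v'}(c')=P_v(c)$ to be φ. On each other panel $P_j(c')$, define it to be the restriction of $\phi_{\{v,j\}}$.

We claim that φ′ is a germ from c′ to d′. By uniqueness, the maps $\phi_J$ agree on their common residues. Adjacency, Farey structures and matching of orientations each involve only two vertices of c′. They can therefore be checked in a residue $R_J(c)$ with v ∈ J and |J| ≤ 3, where φ′ agrees with $\phi_J$. The same holds for the mark of {k,l} on $P_j(c')$ if v′ is one of j, k, l.

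Consider any other mark. If v ≁ j, it is preserved by lemma 3.4, applied in both X and Y. If v ∼ j, apply proposition 3.1 to the neighbors v′, k, l of $P_j(c')$.

- If $\Lambda_{v'}=\Lambda_k^x$, the mark of {k,l} is x.
- If $\Lambda_{v'}=\Lambda_k$, compare the marks of {v′,k} and {v′,l}. If they agree, their common value is the mark of {k,l}. If they differ, that mark is the third colour.

The same rules hold in Y, and φ′ preserves the data to which they refer. This proves the claim.

So φ can be continued along every gallery from c. Suppose a closed gallery lies in a residue $R_J$ of rank 2. For any vertex l outside J, the continued germs on the panels of J and of l are, by uniqueness, all restrictions of the single map $\phi_{J\cup\{l\}}$. Hence the germ returns to its initial value. The image gallery is also closed and lies in a residue of rank 2.

Continuation thus gives a map on homotopy classes of galleries, together with bijections of their last chambers which respect the gluings. This is a map $\tilde X\to\tilde Y$. The inverse germ gives its inverse. □

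## §5. The Eisenstein Complexes

### 5.1. The construction

Let $\mathcal E=\mathbf Z[e^{2\pi i/3}]$. By a *lattice* we now mean an integral Hermitian $\mathcal E$-lattice L of signature (n,1) with $2L^*\subset L$. Let $L_n$ and $L'_n$ be the lattices given by the two forms in §1, with bases $e_0,\dots,e_n$.

A *root* is a vector r of positive norm such that $L=\mathcal Er\oplus r^\perp$. Equivalently, $\langle r,L\rangle\subset\langle r,r\rangle\mathcal E$. Its norm is 1 or 2. Its *mirror* is the hyperplane $r^\perp$ in the complex ball B(L) of negative lines. Let B°(L) be the complement of the mirrors. A *cusp* is an isotropic line of L.

If two distinct mirrors meet, then $|\langle r,s\rangle|^2<\langle r,r\rangle\langle s,s\rangle$. Since ⟨r,s⟩ is divisible by both norms, it is zero. So the arrangement is orthogonal in the sense of [ACT2].

Similarly, the roots orthogonal to a cusp ρ have pairwise proportional or orthogonal images in $\rho^\perp/\rho$. Thus, in Siegel coordinates $B(L)\cong\mathbf C^{n-1}\times(\text{half plane})$, the mirrors through ρ have the form

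$$z_i=a,\qquad a\in S_i,\quad 1\le i\le m, \tag{5.1}$$

where m ≤ n−1 and each $S_i\subset\mathbf C$ is infinite and discrete.

Let Γ be a neat subgroup of finite index in PU(L), and put Z = B°(L)/Γ. The toroidal compactification $\bar Z$ of B(L)/Γ is smooth, and $\bar Z-Z$ is a divisor with normal crossings. Remove from B°(L) the preimage of a regular neighborhood of this divisor, consisting of thin tubes about the mirrors and small horoballs at the cusps.

The result is a manifold with corners W(L), having one face for each mirror and each cusp. A set τ of faces has non-empty intersection $F_\tau$ exactly when the corresponding lines are pairwise orthogonal.

- If τ consists of k mirrors, then $F_\tau\cong W(\tau^\perp)\times(S^1)^k$. Here we use that a vector of $\tau^\perp$ is a root of L exactly when it is a root of $\tau^\perp$.
- If τ consists of a cusp and k mirrors, then by (5.1), $F_\tau$ is a product of a Euclidean space, k circles, and m−k planes with infinitely many discs removed.

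In particular, $F_\tau$ is connected. A *face* of the universal covering manifold $\tilde W(L)$ is a component of the preimage of a face of W(L). Let N(L) be the nerve of the faces of $\tilde W(L)$.

**Lemma 5.1.** *Let σ be a simplex of N(L) lying over τ. If τ consists of mirrors, the link of σ is $N(\tau^\perp)$. If τ consists of a cusp and k mirrors, the link is a join of m−k infinite discrete sets.*

*Proof.* Let $M_\tau$ be the complement in B(L) of those mirrors which belong to τ or are orthogonal to all members of τ. The inclusion $F_\tau\to M_\tau$ is a homotopy equivalence. This follows from orthogonal projection onto $B(\tau^\perp)$ in the first case, and from (5.1) in the second. The inclusion factors through W(L), so $\pi_1(F_\tau)$ injects in $\pi_1(W(L))$.

Let β be a further face meeting $F_\tau$. The map $\pi_1(F_\beta)\to\pi_1(M_{\tau\cup\beta})$ is split by $\pi_1(F_{\tau\cup\beta})$. Its kernel is normally generated by meridians of the mirrors which are removed from $M_\beta$ but not from $M_{\tau\cup\beta}$. These meridians are trivial in $M_\tau$.

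Hence $\pi_1(F_\beta)$ and $\pi_1(F_{\tau\cup\beta})$ have the same image in $\pi_1(M_\tau)$. Since $\pi_1(F_\tau)$ injects there, we obtain

$$\pi_1(F_\tau)\cap\pi_1(F_\beta)=\pi_1(F_{\tau\cup\beta}).$$

By induction, every non-empty intersection of faces of $\tilde W(L)$ is connected, and is the universal cover of the corresponding $F_\tau$. So the link of σ is the nerve of the faces of $\tilde F_\tau$. The lemma follows from the two product descriptions. □

### 5.2. Lattices of signature (3,1)

We use three known results.

(I) Every unimodular lattice of signature (n,1), n ≥ 1, is isomorphic to $L_n$ [Al].

(II) The orbifold $B^\circ(L_3)/PU(L_3)$ is the moduli space of curves of genus 0 with six unordered points ([DM]; see [ACT3] for this form of the statement).

(III) The orbifold $B^\circ(L_4)/PU(L_4)$ is the moduli space of smooth cubic surfaces. Under this identification, the reflections of order 2 in vectors of norm 2 correspond to the Eckardt involutions ([ACT1], §§2 and 11). These are the involutions x ↦ −x of the surfaces $x^2\ell(y)+f(y)=0$, where ℓ is a linear form and f is a cubic form in three variables.

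**Proposition 5.2.** *Let L have signature (3,1). If det L = −1, then $N(L)\cong C(\Sigma_{0,6})$. If det L = −2, then $N(L)\cong C(\Sigma_{1,3})$.*

*Proof.* Let Σ be the surface in question, and let $\mathcal M$ be its moduli orbifold, with unordered marked points.

*Step 1: $\mathcal M\cong B^\circ(L)/\Gamma_0$ for a subgroup $\Gamma_0$ of finite index in PU(L).*

For determinant −1, this is (I) and (II).

Suppose the determinant is −2. Then $L^*/L\cong\mathcal E/2$, and a generator g has norm in ½+**Z**. Adjoin an orthogonal vector u of norm 2. The lattice generated by L, u and g+u/2 is unimodular. By (I) we may identify it with $L_4$, and then $L=u^\perp$.

A mirror $r^\perp$ of $L_4$ meets B(L) exactly when |⟨r,u⟩| is 0 or 1. In the first case, r is a root of L of norm 1. In the second case, normalize r so that ⟨r,u⟩ = 1. Then 2r−u is a root of L of norm 2.

Conversely, if s is a root of L of norm 2, then s/2 generates $L^*/L$. So (εs+u)/2 is a root of $L_4$ for some unit ε. It follows that $B^\circ(L)=B(L)\cap B^\circ(L_4)$.

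Let $\Gamma_0$ be the group induced on B(L) by its stabilizer in $PU(L_4)$. By (III), $B^\circ(L)/\Gamma_0$ is a component of the moduli space of smooth cubic surfaces with a chosen Eckardt involution, with automorphisms taken modulo that involution.

Such a surface is equivalent to a smooth plane cubic f = 0 together with a transverse line ℓ = 0. This in turn is equivalent to a curve of genus 1 with three unordered points. Step 1 follows.

Choose $\Gamma\subset\Gamma_0$ in 5.1. Then Z is a finite orbifold cover of $\mathcal M$, and its universal cover is the Teichmüller space of Σ. Let $\bar{\mathcal M}$ be the coarse Deligne–Mumford compactification.

For a family of smooth pointed curves on the complement of a divisor with normal crossings, the classifying map extends across the divisor to the coarse compactified moduli space. This follows from stable reduction and the extension theorem of [JO] and [Mo]. So we have a morphism $p:\bar Z\to\bar{\mathcal M}$.

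*Step 2: p is finite.*

Suppose that p contracts a complete curve C. By Borel's extension theorem [Bo], the period map extends from $\bar{\mathcal M}$ to the Baily–Borel compactification of $B(L)/\Gamma_0$. Hence C is contracted in that compactification too. So C lies in a cusp divisor A, which is an abelian surface with negative normal bundle.

Let V be a small connected neighborhood of C. Since V maps into a small neighborhood of one stable curve, the image of $\pi_1(V\cap Z)$ in the mapping class group is virtually a group of multitwists. Its image in Γ is therefore virtually abelian.

On the other hand, $\pi_1(V\cap Z)$ surjects onto $\pi_1(V-A)$. The space V−A contains the normal circle bundle of A over C, which has non-zero degree. Consequently the image in the cusp subgroup of Γ contains two elements whose commutator is central and of infinite order. Such a group is not virtually abelian. This contradiction proves Step 2.

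*Step 3.* By Step 2, $\bar Z$ is the normalization of $\bar{\mathcal M}$ in Z. This normalization is the quotient of the augmented Teichmüller space by $\pi_1(Z)$ (see [HV]).

The faces of $\tilde W(L)$ correspond to the lifts of the boundary divisors, and hence to the loci where a given curve is pinched. Several faces meet exactly when their curves can be pinched simultaneously. Thus their nerve is C(Σ). □

**Corollary 5.3.** *If M has signature (2,1) and determinant −1 or −2, then $N(M)\cong C(\Sigma_{0,5})$.*

*Proof.* By lemma 5.1, N(M) is a vertex link in $N(M\oplus\langle1\rangle)$. So it is $C(\Sigma_{0,5})$ or complete bipartite.

In the second case, its two sides would lie over two mutually orthogonal sets of lines. Each set is infinite, since it consists of all roots and cusps orthogonal to a given one, and the stabilizer of that one has infinite orbits on it. But a non-degenerate 3-dimensional space does not contain two mutually orthogonal subspaces of dimension at least 2. □

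### 5.3. The two series

Choose a chamber of $N(L_n)$ lying over $\{e_1,\dots,e_n\}$. Let $E_n$ be the union of the chambers joined to it by galleries. Define $E'_n\subset N(L'_n)$ in the same way.

**Proposition 5.4.** *For n ≥ 4, both $E_n$ and $E'_n$ are curve geometries. Each has a chamber whose diagram is a star with n−1 leaves. The complex $E'_n$ has a residue $C(\Sigma_{1,3})$, and $E_n$ has none.*

*Proof.* The orthogonal complement of a set of orthogonal roots has determinant −1 in $L_n$, and determinant −1 or −2 in $L'_n$. By lemma 5.1 and proposition 5.2, each residue of rank 3 is therefore $C(\Sigma_{0,6})$, $C(\Sigma_{1,3})$, or a join of three infinite sets. The second possibility does not occur for $L_n$. It occurs for $L'_n$ as the link of $\{e_1,\dots,e_{n-3}\}$.

Move $e_1$ to a vertex lying over the cusp $\rho=e_0+e_1$. For distinct i, j ≥ 2, we have $e_i\not\sim e_j$ by lemma 5.1, and $\rho\sim e_i$ by corollary 5.3. □

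## §6. Proof of the Main Theorem

Let X be a curve geometry, and let J be a component of the diagram of a chamber. Call J *exceptional* if, after some moves within J, the panel of one of its vertices has an exceptional triple of neighbors. Otherwise call J *ordinary*.

By (2.1) and lemmas 2.2 and 3.4, moves within J do not affect the diagram, Farey structures or marks of any other component. So we may simplify the components one at a time. This is done by the next two lemmas, which are proved at the end of the section.

**Lemma 6.1.** *Suppose J is ordinary. After moves within J, every block of its diagram is a vertex, an edge or a triangle. Moreover, there are then a pants decomposition d of a connected surface, an isomorphism of diagrams J → d, and pointed bijections of the corresponding panels preserving Farey structures and marks.*

**Lemma 6.2.** *Suppose J is exceptional. Then |J| ≥ 4, and after moves within J its diagram is complete and has one of two forms:*

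*(α) every triangle is a tripod;*

*(β) there is a vertex a such that the triangles containing a are kites with apex a, and all other triangles are tripods.*

We also need an observation about orientations.

(6.1) *Suppose the cycles of a diagram are generated by triangles. Then any system of pointed bijections of panels which preserves the diagram, the Farey structures and the marks can be modified into a germ.*

Indeed, matching is consistent around every triangle. So in each of the two chambers we can choose orientations which are matched along all edges. By (2.2), the structures on a given panel are among Λ and $\Lambda^x$, for one Λ and one x. The map t ↦ −t fixes the base point ∞, preserves these structures and all marks, and reverses orientation. Composing with it where necessary gives a germ.

(If both structures occur, the only marks are x and P−x, by proposition 3.1. So t ↦ −t does preserve all marks in that case too.)

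In the forms (α) and (β), the table in 2.4 determines each pointed panel, with its structures and marks, up to isomorphism. Every mark is the colour of the base point. When a second structure occurs, it is $\Lambda_a=\Lambda^x$, where Λ is the common structure of the other neighbors and x is the colour of the base point. By (6.1), any two chambers of the same rank and the same form are therefore related by a germ.

*Proof of part (b).* By proposition 5.4, $E_n$ and $E'_n$ are irreducible curve geometries. Their universal covers are distinguished from each other by their residues of rank 3.

Each has a diagram containing a *claw*, that is, a vertex with three pairwise non-adjacent neighbors. This cannot happen on a surface, where a curve lies on at most two pairs of pants. □

*Proof of part (a).* In an ordinary triple the three sets U cover the panel, so some pair is adjacent. A claw therefore gives an exceptional triple, and lemma 6.2 applies to $E_n$ and $E'_n$.

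Since $E_n$ has no kite, it has a chamber of form (α). If $E'_n$ also had one, proposition 4.1 would contradict part (b). So $E'_n$ has a chamber of form (β).

Now apply lemmas 6.1 and 6.2 to all components of a chamber of X. Let Y be the join of the following complexes: the curve complex supplied by lemma 6.1 for each ordinary component, $E_m$ for each component of form (α) with m vertices, and $E'_m$ for each component of form (β) with m vertices.

By (6.1), there is a germ from X to Y. So $\tilde X\cong\tilde Y$ by proposition 4.1, and $\tilde Y$ has the required form by 2.2. □

*Proof of part (c).* Let L be the diagonal lattice with norms −1, 1, 2, 2. Let X be the union of the chambers of N(L) joined by galleries to a chamber c lying over $\{e_1,e_2,e_3\}$.

The complement of a root of norm 2 has determinant −2. If M is the complement of a root of norm 1, then $M^*$ with its form doubled is a lattice of determinant −2, having the same mirrors and cusps as M. By lemma 5.1 and corollary 5.3, the link of each root vertex of X is $C(\Sigma_{0,5})$, and the link of each cusp vertex is complete bipartite.

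The diagram of c is thus a triangle. Moving one vertex destroys the adjacency of the other two exactly when it is moved to a cusp. This is possible for $e_1$. It is impossible for $e_2$ and $e_3$, because $-|z|^2+2|w|^2$ has no non-trivial zero over $\mathcal E$.

So exactly one of the three panels has this property. The corresponding numbers for a tripod, a necklace and a kite are 3, 0 and 2. Hence the universal covering complex of X is not a curve complex. □

*Proof of the corollary.* Such a complex X is a curve geometry, and $X=\tilde X$ by lemma 2.1.

If its rank is at least 5, every residue of rank 4 is a curve complex. So no diagram contains a claw, and no exceptional factor occurs in part (a).

In rank 4, part (a) leaves only $\tilde E_4$ and $\tilde E'_4$ besides the curve complexes. By lemma 2.1, these are the ordinary universal covering complexes of $E_4$ and $E'_4$. So they do satisfy the hypothesis. □

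It remains to prove the two lemmas.

*Proof of lemma 6.1.* If |J| is 1 or 2, use $\Sigma_{0,4}$ or $\Sigma_{0,5}$. Assume that |J| ≥ 3.

Let u be the tip of a handle, and let s be its unique neighbor (lemma 3.2). All triples are ordinary. So, by proposition 3.1, the other neighbors of $P_s$ have a common structure Λ, and u ≻ a for each such neighbor a. Moreover $\Lambda_u=\Lambda^x$, where x is the colour of s, and every pair of these other neighbors has mark x. Any two of them thus form with s a tripod, or a kite with apex s.

It follows that neither u nor s lies on an induced cycle of length at least 4, lies on a necklace, or is a non-apex vertex of a kite.

Moving a vertex v other than u and s keeps u a tip. If v ∼ s, the handle u, s, v remains a handle. If v ≁ s, this follows from (2.1) and lemma 2.2.

Now move within J so as to maximize the number of tips. We claim that there is then no kite, no necklace, and no induced cycle of length at least 4. Consider the following moves.

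- Given a kite with apex a and other vertices b, u, move b so that u ≁ a. Then u becomes a new tip.
- Given a necklace, move one vertex into the mark of the other two. This produces a kite.
- Given an induced cycle $v_1,\dots,v_m$ with m ≥ 4, the path $v_m,v_1,v_2$ is a chain, by lemma 3.2. Move $v_1$ into the mark of $\{v_2,v_m\}$. By (2.1), the vertices $v_2,\dots,v_m$ now form an induced cycle. If m = 4, it is a necklace, by lemma 3.3.

None of these moves destroys a tip. Performing them in succession, starting from any of the three configurations, would increase the number of tips. This proves the claim.

So all triangles are tripods. There is no complete subgraph on four vertices and no claw, since either would give an exceptional triple. By lemma 3.3, no four vertices span exactly five edges.

A graph with no such four vertices and no induced cycle of length at least 4 has complete blocks. Hence every block is an edge or a triangle, and every vertex lies in at most two blocks.

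Take one pair of pants for each block, and one more for each vertex lying in just one block. Each vertex is then assigned to two pairs of pants. Glue these together along a boundary curve. The result is a planar surface with a pants decomposition having the given diagram.

For each tip u with neighbor s, the curve s cuts off a four-holed sphere containing u. Replace this piece by a one-holed torus in which u is non-separating. We obtain a pants decomposition d with the same diagram and the same tips as J, in which all triangles are tripods.

It remains to check that these data determine each pointed panel $P_v$, with its structures and marks. If a neighbor of v is a tip, this was shown at the start of the proof.

Otherwise all neighbors have the same structure, and all pairs have type A. The adjacent pairs are marked by the colour of v. The non-adjacent pairs form a complete bipartite graph whose sides have at most two vertices. By case 1 of proposition 3.1, their marks give a proper edge colouring of this graph by the other two colours. Such a colouring is unique up to exchanging the two colours, and the exchange is realized by t ↦ t+1. □

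*Proof of lemma 6.2.* We first show that if a panel P has an exceptional triple, then one of the following holds.

(1) All neighbors have the same structure, and all pairs have the same type, $A_x$ or $B_x$.

(2) There is a neighbor l such that k ≻ l for every other neighbor k. All pairs of these other neighbors have type $A_x$, and $\Lambda_l=\Lambda_k^x$.

Consider any set of neighbors with the same structure, containing three whose marks all equal x. By proposition 3.1, the marks joining a fourth member to these three either all equal x, or are pairwise distinct and different from x. The second alternative would require four colours. It follows that all pairs in the set have the same type. This gives (1) if only one structure occurs on P.

Otherwise, by (2.2) and proposition 3.1, the neighbors form two non-empty sets D and S, each with a common structure, and k ≻ l for all k ∈ D and l ∈ S. If |S| = 1, then (2) holds.

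Suppose that |S| ≥ 2. Since there is an exceptional triple, |D|+|S| ≥ 4. Choose j ∈ S and three further neighbors, including at least one from each set. View them from j.

We may assume that those in D have position (23). By proposition 3.1(b), those in S have a common position, which we may take to be (1) or (14).

Let w be a vertex labelled 24. On P(w), the three chosen neighbors all have the structure $\Lambda_w$. Their marks with w are [3] for members of D and [1] for members of S. Two of these marks agree, so the corresponding neighbors form with w a triple with equal marks. The third mark is different. This contradicts what we just proved about neighbors with the same structure. Hence (1) or (2) holds.

In both cases, all neighbors of P are pairwise adjacent when its vertex lies in the common mark x.

Move so that $P=P_v$ has an exceptional triple and v ∈ x. Then v and its neighbors form a complete graph K with at least four vertices. We check that for each j ∈ K−v, the panel $P_j$ has an exceptional triple whose mark contains j.

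- In case (1) with type A, let k, l be two further vertices of K. On $P_j$, the pairs {v,k} and {v,l} have type A and are marked by the colour of j. So the triple v, k, l falls under case 3 of proposition 3.1.
- In case (1) with type B, we have k ≻ v and l ≻ v on $P_j$. So case 4 holds, and j lies in the mark because k ∼ v.
- In case (2) with j ≠ l, take k ∈ D−j. On $P_j$, the pair {v,k} has type A and is marked by the colour of j, while v ≻ l. So case 4 holds.
- In case (2) with j = l, all pairs {v,k} with k ∈ D have type B on $P_l$ and are marked by the colour of l. So case 3 holds.

Therefore the neighbors of each j ∈ K are pairwise adjacent. In particular, each of them is equal or adjacent to v, and so lies in K. Since J is connected, K = J.

The same list determines the triangles not containing v. Case (1) with type A gives form (α). Case (1) with type B gives form (β) with a = v. Case (2) gives form (β) with a = l. □

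## References

[Al] Allcock, D.: New complex- and quaternion-hyperbolic reflection groups. Duke Math. J. 103 (2000), 303–333

[ABL] Allcock, D., Basak, T., Looijenga, E.: The moduli space of cubic surfaces and its orbifold fundamental group. arXiv:2610.16080

[ACT1] Allcock, D., Carlson, J., Toledo, D.: The complex hyperbolic geometry of the moduli space of cubic surfaces. J. Algebraic Geom. 11 (2002), 659–724

[ACT2] Allcock, D., Carlson, J., Toledo, D.: Orthogonal complex hyperbolic arrangements. Contemp. Math. 312 (2002), 1–8

[ACT3] Allcock, D., Carlson, J., Toledo, D.: Hyperbolic geometry and the moduli space of real binary sextics. Progr. Math. 260 (2007), 1–22

[AL] Aramayona, J., Leininger, C.: Finite rigid sets in curve complexes. J. Topol. Anal. 5 (2013), 183–203

[BeM] Behrstock, J., Margalit, D.: Curve complexes and finite index subgroups of mapping class groups. Geom. Dedicata 118 (2006), 71–85

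[Bo] Borel, A.: Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem. J. Differential Geom. 6 (1972), 543–560

[BrM] Brendle, T., Margalit, D.: Normal subgroups of mapping class groups and the metaconjecture of Ivanov. J. Amer. Math. Soc. 32 (2019), 1009–1070

[DM] Deligne, P., Mostow, G.: Monodromy of hypergeometric functions and non-lattice integral monodromy. Publ. Math. IHES 63 (1986), 5–89

[Gr] Grothendieck, A.: Esquisse d'un programme. London Math. Soc. Lecture Note Ser. 242 (1997), 5–48

[Har] Harer, J.: The virtual cohomological dimension of the mapping class group of an orientable surface. Invent. Math. 84 (1986), 157–176

[Hav] Harvey, W.: Boundary structure of the modular group. Ann. of Math. Stud. 97 (1981), 245–251

[HV] Hinich, V., Vaintrob, A.: Augmented Teichmüller spaces and orbifolds. Selecta Math. 16 (2010), 533–629

[Iv] Ivanov, N.: Automorphisms of complexes of curves and of Teichmüller spaces. Internat. Math. Res. Notices (1997), no. 14, 651–666

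[JO] de Jong, A. J., Oort, F.: On extending families of curves. J. Algebraic Geom. 6 (1997), 545–562

[Ko] Korkmaz, M.: Automorphisms of complexes of curves on punctured spheres and on punctured tori. Topology Appl. 95 (1999), 85–111

[Lu] Luo, F.: Automorphisms of the complex of curves. Topology 39 (2000), 283–298

[Lu1] Luo, F.: Grothendieck's reconstruction principle and 2-dimensional topology and geometry. Commun. Contemp. Math. 1 (1999), 125–153

[Mo] Mochizuki, S.: Extending families of curves over log regular schemes. J. Reine Angew. Math. 511 (1999), 43–71

[MR] Mühlherr, B., Ronan, M.: Local to global structure in twin buildings. Invent. Math. 122 (1995), 71–81

[RS] Rafi, K., Schleimer, S.: Curve complexes are rigid. Duke Math. J. 158 (2011), 225–246

[Ti] Tits, J.: Buildings of spherical type and finite BN-pairs. Lecture Notes in Math. 386, Springer, 1974

[Ti1] Tits, J.: A local approach to buildings. In: The geometric vein, Springer, 1981, 519–547
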